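\documentclass[letterpaper,11pt]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{xcolor}
\usepackage[breaklinks,colorlinks,citecolor=teal,linkcolor=teal,urlcolor=teal]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\fm{\mathfrak{m}}
\def\reg{\mathrm{reg}}
\def\sing{\mathrm{sing}}
\def\rat{\dashrightarrow}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rd}{rd}

\begin{document}

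\title{The divisors missed by the Nash map in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the birational types of the essential divisors over complex threefolds that lie outside the image of the Nash map. They are exactly the surfaces $C\times\P^1$ where $C$ has genus at most $3$, or is hyperelliptic, or has genus $4$ and a point with Weierstrass semigroup $\langle 3,5\rangle$. Each type occurs over an isolated hypersurface singularity, in both the algebraic and the analytic category. In arbitrary dimension, we show that if such a divisor is a conic bundle over a variety that is not uniruled, then the bundle is birationally trivial and its base has bounded covering gonality.
\end{abstract}

\maketitle

\section{Introduction}

To each maximal family of arcs through the singular locus of a variety, Nash \cite{Nas} attached a divisor over the variety. This divisor is essential, which means that it is visible on every resolution, and Nash asked whether all essential divisors are obtained in this way. Let us say that an essential divisor is \emph{missed} if it is not. Surfaces have no missed divisors, by the theorem of Fern\'andez de Bobadilla and Pe Pereira \cite{FP}. Missed divisors were found by Ishii and Koll\'ar \cite{IK} in dimension at least $4$, and by de Fernex \cite{dF} in dimension $3$.

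Lejeune-Jalabert and Reguera \cite{LJR} proved that a missed divisor is uniruled, and pointed to the problem of understanding which uniruled divisors are missed. In dimension $3$ their theorem leaves as candidates the surfaces birational to $C\times\P^1$, for an arbitrary curve $C$. In all the three-dimensional examples known to us, $C$ is rational.

In this paper we find the exact list of curves that occur. It consists of the curves of genus at most $3$, the hyperelliptic curves, and the curves of genus $4$ with an equation
\[
y^3+a(z)y+b(z)=0,\qquad \deg a\le 3,\quad \deg b=5.
\]
For instance, the Nash map of the terminal singularity
\[
x^2=y^2z+z^{2g+1}+t^{6g+3}
\]
misses a surface ruled over a curve of genus $g$, and the Nash map of
\[
x^2=y^3+z^5+t^{45}
\]
misses a surface ruled over a non-hyperelliptic curve of genus $4$. On the other hand, over any threefold, an essential divisor that is ruled over a general curve of genus $4$, or over a non-hyperelliptic curve of genus at least $5$, comes from a family of arcs. We also show that the list is the only constraint on the collection of non-rational missed divisors of a threefold.

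Both directions rest on one observation. Suppose that a partial resolution is singular along a curve of positive genus, and that the exceptional surfaces through this curve are rational. Then the ruled surfaces needed to resolve the curve cannot be avoided by choosing another resolution. This produces the examples. Conversely, the minimal model program shows that every non-rational missed divisor arises in this manner over a terminal point, where it can be studied through a fibration in curves of genus at most one. Part of the argument works in every dimension, and shows that being uniruled is never sufficient for a variety to occur as a missed divisor.

Sections~\ref{s:arcs} and~\ref{s:analytic} contain the tools, and the theorems are stated in Section~\ref{s:results}. The examples occupy Sections~\ref{s:first} and~\ref{s:second}, and the restrictions are proved in Sections~\ref{s:mmp} and~\ref{s:three}. The last section compares our list with the work of Prokhorov and Stepanov on divisors of small discrepancy.

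All varieties are irreducible and defined over $\C$. They are not assumed to be normal or to have isolated singularities. For the language of the minimal model program we follow \cite{KM,Kol}.

\section{Arcs and essential divisors}
\label{s:arcs}

A \emph{resolution} of a variety $X$ is a proper birational morphism $f\colon W\to X$ with $W$ smooth. A \emph{divisor over $X$} is a prime divisor $E$ on some resolution, and two such divisors are identified when they define the same valuation $\val_E$. We call $E$ \emph{essential} if, for every resolution $f$, its center is an irreducible component of $f^{-1}(X_\sing)$.

We write $J_m(X)$ for the jet schemes, $J_\infty(X)$ for the arc space, and $\pi_X\colon J_\infty(X)\to X$ for the projection. If $E$ is a prime divisor on a resolution $f\colon W\to X$, we set
\[
N_E(X):=\overline{f_\infty\big(\pi_W^{-1}(E)\big)}\subset J_\infty(X).
\]
This set is irreducible and depends only on $\val_E$. Its generic point is an arc inducing $\val_E$, so different divisors give different sets. If $Y\to X$ is a birational morphism and $E$ has a center on $Y$, then $N_E(Y)$ has dense image in $N_E(X)$.

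We call $E$ a \emph{Nash divisor} if $N_E(X)$ is an irreducible component of $\pi_X^{-1}(X_\sing)$. Every component is of this form, and every Nash divisor is essential \cite{Nas,IK}. The resulting injection is the \emph{Nash map}. Thus a missed divisor is an essential divisor that is not a Nash divisor. These notions do not change if $X$ is replaced by an open set meeting the center of $E$.

We need one criterion for being a Nash divisor and one for not being one. The first is the argument of \cite{LJR}, which we repeat because we use it for components of any codimension.

\begin{lem}
\label{l:wedge}
Let $f\colon W\to X$ be a resolution, $Z$ an irreducible component of $f^{-1}(X_\sing)$, and $E$ the divisor obtained by blowing up the generic point of $Z$. If $Z$ is not covered by rational curves contracted by $f$, then $E$ is a Nash divisor.
\end{lem}

\begin{proof}
The generic point $\alpha$ of $N_E(X)$ is the image of the generic point of $\pi_W^{-1}(Z)$. Suppose that $E$ is not a Nash divisor. By Reguera's curve selection lemma \cite{Reg}, there are a field $K$ and a morphism $\Phi\colon\Spec K[[s,t]]\to X$ whose special arc $s=0$ is $\alpha$ and whose generic arc lies in $\pi_X^{-1}(X_\sing)\smallsetminus N_E(X)$. After blowing up closed points of the source, we obtain a regular surface $\Sigma$ and a lift $\Psi\colon\Sigma\to W$.

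The closed fiber $\Gamma\subset\Sigma$ is a point or a connected union of projective lines over finite extensions of $K$. It is mapped into $f^{-1}(X_\sing)$, and one of its points is mapped to the generic point $\eta$ of $Z$. Consider a component $\P^1_{K'}$ of $\Gamma$ having a point over $\eta$. Since $Z$ is a component of $f^{-1}(X_\sing)$, the generic point of $\P^1_{K'}$ is mapped to $\eta$ too. The induced map $\P^1_{K'}\to Z_{K'}$ is constant, for otherwise it would spread out to a covering family of rational curves on $Z$ contracted by $f$. By connectedness, $\Psi(\Gamma)=\{\eta\}$.

The proper transform of the curve $t=0$ meets $\Gamma$ and is mapped into $f^{-1}(X_\sing)$, so its generic point is also mapped to $\eta$. The generic arc of $\Phi$ therefore lifts to $\pi_W^{-1}(Z)$ and belongs to $N_E(X)$, a contradiction.
\end{proof}

The second criterion follows the idea of \cite{IK,dF} of moving arcs off a singular point of a partial resolution, along a Cartier divisor. We obtain the motion from a dimension count on jets; related counts appear in \cite[Section~6]{dF} and \cite{dFW}.

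\begin{lem}
\label{l:slide}
Let $Y$ be a variety with terminal hypersurface singularities, and let $F\subset Y$ be an effective Cartier divisor with irreducible components $F_j$. Then $\pi_Y^{-1}(F)=\bigcup_jN_{F_j}(Y)$. In particular, if $Y\to X$ is a birational morphism sending $F$ into $X_\sing$, then a divisor with center in $F\cap Y_\sing$ is not a Nash divisor over $X$.
\end{lem}

\begin{proof}
Let $n=\dim Y$, and let $\tau_m\colon J_m(Y)\to Y$ be the projection. By \cite{EM}, the jet schemes of a terminal local complete intersection are normal, so $J_m(Y)$ is a normal variety of dimension $n(m+1)$. Locally it is cut out by $m+1$ equations in a smooth variety of dimension $(n+1)(m+1)$, and one of these is the equation of $Y$. Hence $J_m(Y)$ is singular along $\tau_m^{-1}(Y_\sing)$, and this set has codimension at least $2$. As $\tau_m^{-1}(F)$ has pure codimension $1$, its subset $\tau_m^{-1}(F\cap Y_\reg)$ is dense.

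Jets at smooth points lift to arcs, and $J_\infty(Y)$ has the limit topology. It follows that $\pi_Y^{-1}(F\cap Y_\reg)$ is dense in $\pi_Y^{-1}(F)$, which gives the first assertion. If $E$ has center in $F\cap Y_\sing$, then $N_E(Y)\subset N_{F_j}(Y)$ for some $j$, and $E\ne F_j$. Therefore $N_E(X)\subsetneq N_{F_j}(X)\subset\pi_X^{-1}(X_\sing)$.
\end{proof}

For a variety $V$, we denote by $\rd(V)$ the dimension of the general fiber of the maximal rationally connected fibration of a smooth projective model. Thus $\rd(V)=0$ if and only if $V$ is not uniruled. By \cite{GHS}, if $V\rat S$ is dominant with rationally connected general fibers of dimension $k$, then $\rd(V)=\rd(S)+k$. In particular, $\rd(V)=1$ if and only if $V$ is birational to a conic bundle over a variety that is not uniruled. A surface has $\rd=2$ when it is rational, and $\rd=1$ when it is ruled over a curve of positive genus.

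\section{Analytic resolutions}
\label{s:analytic}

An \emph{analytic resolution} is a proper bimeromorphic morphism from a complex manifold. It was discovered in \cite{dF} that allowing such resolutions can make the set of essential divisors smaller, although it still contains the Nash divisors. We work with a property that is stronger than being essential in either category.

Let $E$ be a divisor over $X$ whose center is a singular point $O$. We call $E$ \emph{persistent} if its center is a divisor on every analytic resolution of every Euclidean neighborhood of $O$. This property depends only on the analytic germ of $X$ at $O$.

The next lemma is our source of persistent divisors. As in \cite{dF,JK}, the strategy is to force an arbitrary resolution to factor locally through a given model. Here the factorization comes from the principle, due to Abhyankar, that indeterminacy of a map from a smooth variety produces rational curves.

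\begin{lem}
\label{l:persistent}
Let $X'\to X$ be a birational morphism from a normal variety of dimension $n\ge3$. Let $Z\subset X'$ be a subvariety of codimension $2$ that is not uniruled and is mapped to a point $O\in X_\sing$. Assume that every prime divisor $T\subset X'$ that contains $Z$ and is mapped to $O$ either has $\rd(T)\ne1$ or is persistent. Then every exceptional divisor $E$ of the minimal resolution of $\Spec\cO_{X',Z}$ is persistent.
\end{lem}

\begin{proof}
The statement only involves a neighborhood of the generic point of $Z$, so we may assume that $X$ is affine and $X'$ is projective over $X$.

Suppose that the center $Z_M$ of $E$ on some analytic resolution $M$ is not a divisor. Make $Z_M$ smooth by blow-ups that do not affect its general point, and then blow it up. This lowers the discrepancy of $E$ over the ambient manifold, so after finitely many repetitions the center becomes a divisor. We may thus assume that $Z_M$ is smooth of codimension $c\ge2$ and that $E$ is the exceptional divisor of its blow-up. The map $E\rat Z$ has one-dimensional general fibers, and it contracts the general fiber $\P^{c-1}$ of $E\to Z_M$ because $Z$ is not uniruled. Hence $c=2$, and $Z_M$ is generically finite over $Z$. In particular $Z_M$ is not uniruled.

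We claim that $M\rat X'$ is holomorphic at a general point $w\in Z_M$. Resolve this map by blow-ups with smooth centers, starting with $Z_M$, and let $q\colon\widetilde M\to X'$ be the resulting morphism. A center that dominates $Z_M$ has codimension $2$ and is generically finite over $Z_M$. So the exceptional divisors $D_j\subset\widetilde M$ that dominate $Z_M$ are ruled over varieties that are not uniruled, and the fiber $\Gamma_w\subset\widetilde M$ is a connected union of rulings of the $D_j$.

Suppose that $q$ does not contract the rulings of $D_j$. Then $q(D_j)$ is uniruled, so it is different from $Z$. If it contained $Z$, it would be a divisor birational to $D_j$ and mapped to $O$. This divisor has $\rd=1$, and it is not persistent since its center on $M$ is $Z_M$. By hypothesis, then, $q(D_j)$ does not contain $Z$. Now the ruling of $E$ over $w$ is contracted to a general point of $Z$, which lies on none of these sets $q(D_j)$. Since $\Gamma_w$ is connected, all of $\Gamma_w$ is contracted to that point. This proves the claim.

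After modifying $M$ away from the general point of $Z_M$, we may assume that $M\to X'$ is holomorphic. Let $X''\to X'$ be a resolution that is minimal over the generic point of $Z$, and let $S\subset X'$ be the intersection of $n-2$ general very ample divisors. Near $S\cap Z$ the inverse images $S_M\subset M$ and $S''\subset X''$ are resolutions of the normal surface $S$, and $S''$ is the minimal one. Thus $S''\rat S_M$ contracts no curve over $S\cap Z$. But $S''$ contains a general ruling of $E$, which is contracted in $M$. This is a contradiction.
\end{proof}

A \emph{minimal model} over $X$ is a projective birational morphism $Y\to X$ such that $Y$ is terminal and $K_Y$ is relatively nef. If $X$ is quasi-projective, there is one with $Y$ $\Q$-factorial \cite{BCHM}. It is an isomorphism over $X_\reg$. The following fact is standard.

\begin{lem}
\label{l:minimal}
A prime divisor $D$ on a minimal model $Y\to X$ that is mapped to a point of $X_\sing$ is persistent.
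\end{lem}

\begin{proof}
Given an analytic resolution $M$, take a common resolution with morphisms $p\colon\widetilde M\to M$ and $q\colon\widetilde M\to Y$, where $p$ is projective. Let $\Theta=K_{\widetilde M/Y}-K_{\widetilde M/M}$. Then $-\Theta$ is $p$-nef because $K_Y$ is nef over $X$, and $p_*\Theta\ge0$ because $Y$ is terminal. By the negativity lemma $\Theta\ge0$. If $D$ were exceptional over $M$, its coefficient in $\Theta$ would be negative.
\end{proof}

\section{Earlier results and statements}
\label{s:results}

The existence of missed divisors is settled in every dimension.

\begin{thm}[\cite{FP,IK,dF}]
There is an $n$-dimensional variety with a missed divisor if and only if $n\ge3$.
\end{thm}

In the examples of \cite{dF} the missed divisor is a quadric surface. The same is true for the singularities $xy=z^2-t^m$, with $m\ge5$ odd, found by Johnson and Koll\'ar \cite{JK}. Chen \cite{Che} extended their analysis to terminal points of type $cA/r$, and the Nash divisors of other terminal points are studied in \cite{dFW,Lin,FLZ}.

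In the positive direction, we have the following two general results. Further ones are known for special classes. For example, the Nash map is bijective for non-rational normal varieties with a torus action of complexity one \cite{BLM}.

\begin{thm}[\cite{LJR}]
\label{t:LJR}
Every missed divisor is uniruled.
\end{thm}

\begin{thm}[\cite{dFD}]
\label{t:dFD}
Every exceptional prime divisor on a minimal model over $X$ is a Nash divisor.
\end{thm}

We call a smooth projective curve \emph{admissible} if it has genus at most $3$, or is hyperelliptic, or has genus $4$ and a point whose Weierstrass semigroup is generated by $3$ and $5$. In the last case the curve has a vanishing theta characteristic, so a general curve of genus $4$ is not admissible. Our main result is the following.

\begin{thm}
\label{t:main}
A surface is birational to a missed divisor over some three-dimensional variety if and only if it is birational to $C\times\P^1$ for an admissible curve $C$.
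\end{thm}

The existence part is proved in two sharper forms. Each admissible curve of positive genus occurs over a terminal singularity (Theorem~\ref{t:first}). Any finite list of such curves is the complete list of non-rational missed divisors of a hypersurface singularity with a single family of arcs (Theorem~\ref{t:second}). In both cases the divisors are persistent, so the examples are valid in the analytic category as well.

The first step towards the converse holds in every dimension.

\begin{thm}
\label{t:higher}
For every $n\ge3$ there is an integer $c(n)$ with the following property. Let $E$ be a missed divisor over an $n$-dimensional variety, with $\rd(E)=1$. Then $E$ is birational to $V\times\P^1$, where $V$ has a dominant, generically finite rational map of degree at most $c(n)$ to a uniruled variety.
\end{thm}

In particular $V$ is covered by curves of gonality at most $c(n)$. The covering gonality of a smooth hypersurface of dimension $k$ and degree $d\ge k+2$ is at least $d-k$ \cite{BDELU}. So if $V\subset\P^{n-1}$ is a smooth hypersurface of large degree, then every essential divisor birational to $V\times\P^1$ is a Nash divisor. The same conclusion holds for an essential divisor that is a conic bundle without rational section over a variety that is not uniruled.

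By Theorem~\ref{t:main}, the optimal value of $c(3)$ is $3$. We show in Example~\ref{e:higher} that $c(n)\ge n-1$. For $n\ge4$ our constant is not explicit, and we do not obtain a complete list of birational types.

\section{First family of examples}
\label{s:first}

\begin{thm}
\label{t:first}
For every admissible curve $C$ of positive genus, there is a terminal hypersurface singularity of dimension $3$ with a missed divisor that is persistent and birational to $C\times\P^1$.
\end{thm}

The divisors come from the following construction.

\begin{lem}
\label{l:double}
Let $n\ge3$, and let $G(y_1,\dots,y_{n-1},t)$ be weighted homogeneous of odd degree $d=2e+1\ge3$ for positive integer weights $(p_1,\dots,p_{n-1},1)$. Assume that $G(y,1)$ is irreducible and defines a variety $V$ that is not uniruled. Let $Y$ be a neighborhood of the origin $P$ in the hypersurface
\[
x^2=G(y,t)+R(x,y,t),
\]
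where all monomials of the polynomial $R$ have weight larger than $d$ when $x$ is given weight $e$. Let $Y\to X$ be a birational morphism that sends $P$ to a singular point $O$ and is an open immersion where $t\ne0$. Then there is a persistent divisor over $X$ that has center $P$ on $Y$ and is birational to $V\times\P^1$.
\end{lem}

\begin{proof}
The substitution $x=t^e\xi$, $y_i=t^{p_i}\eta_i$ defines a birational morphism to $Y$ from an open subset $X'$ of a hypersurface
\[
\xi^2=tu,\qquad u:=G(\eta,1)+tR'(\xi,\eta,t),
\]
with $R'$ a polynomial. The only divisor of $X'$ mapped to $O$ is $T=\{t=\xi=0\}\cong\A^{n-1}$. It is mapped to $P$, and $\rd(T)\ge2$. Let $Z=\{t=\xi=u=0\}\cong V$. At the generic point of $Z$, the functions $\xi,t,u$ are regular parameters of the ambient space, so $X'$ has a singularity of type $A_1$ there. Its minimal resolution extracts a conic over $\C(V)$ with a rational point. We conclude by Lemma~\ref{l:persistent}, applied to the normal locus of $X'$.
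\end{proof}

Let $C$ be an admissible curve of genus $g\ge1$. We choose a smooth affine plane model $\phi(y,z)=0$ of $C$ and integers $(p,q,d)$ as follows.

\begin{itemize}
\item[(i)] If $C$ is a double cover of $\P^1$, we place a branch point at $0$ and none at $\infty$, and take
\[
\phi=y^2z+b(z),\qquad (p,q,d)=(g,1,2g+1),
\]
where $b$ is monic of degree $2g+1$ with distinct nonzero roots.

\item[(ii)] If $C$ is a plane quartic, we choose the tangent line at a flex as the line at infinity, and get
\[
\phi=y^3+\lambda yz^3+\mu z^4+\cdots,\qquad (p,q,d)=(3,2,9).
\]
Here $(\lambda,\mu)\ne(0,0)$, and the dots involve monomials of degree at most $3$ other than $y^3$.

\item[(iii)] If $C$ has a point with semigroup $\langle3,5\rangle$, the coordinate ring of its complement is generated by functions $z$ and $y$ with poles of order $3$ and $5$. This gives
\[
\phi=y^3+a(z)y+b(z),\qquad (p,q,d)=(5,3,15),
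\]
with $\deg a\le3$ and $b$ monic of degree $5$.
\end{itemize}

In each case
\begin{equation}
\label{eq:G}
G(y,z,t):=t^d\phi(y/t^p,z/t^q)
\end{equation}
is an irreducible polynomial as in Lemma~\ref{l:double}. Recall that a three-dimensional isolated singularity with a Du Val hyperplane section is terminal \cite{Rei}.

\begin{lem}
\label{l:cdv}
The origin is the only critical point of $G$, and the singularity $x^2=G$ is terminal.
\end{lem}

\begin{proof}
Critical points lie on $G=0$ by Euler's formula, and there are none with $t\ne0$ because the curve $\phi=0$ is smooth. The polynomial $G(y,z,0)$ equals
\[
y^2z+z^{2g+1},\qquad y^3+\lambda yz^3,\qquad y^3+z^5
\]
in the three cases. These are simple singularities of type $D_{2g+2}$, $E_7$ and $E_8$, except when $\lambda=0$ in case (ii). In that case, along $t=0$ the vanishing of $\partial_yG$ gives $y=0$, and then $\partial_tG=\mu z^4$. Moreover, the section $t=z$ has equation $x^2=y^3+\mu z^5$ up to terms of higher weight, so it has type $E_8$.
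\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:first}]
In cases (i) and (iii), consider the hypersurfaces
\[
Y\colon\ x^2=G(y,z,t),\qquad X\colon\ x^2=G(y,z,t^3),
\]
and the morphism $Y\to X$ given by $(x,y,z,t)\mapsto(t^dx,t^{2p}y,t^{2q}z,t)$. In case (ii), consider
\[
Y\colon\ x^2=G(y,z,t)+z^5,\qquad X\colon\ x^2=t^{39}\phi(y/t^{13},z/t^8)+z^5,
\]
and the morphism $(x,y,z,t)\mapsto(t^{15}x,t^{10}y,t^6z,t)$. We work in neighborhoods of the origins $P\in Y$ and $O\in X$.

The point $P$ is terminal. In cases (i) and (iii) this is Lemma~\ref{l:cdv}. In case (ii), the singularity is isolated because $z^5$ has larger weight than $G$, and the section $t=0$ is Du Val.

The section $t=0$ of $X$ is a Du Val singularity of type $D_{2g+2}$ or $E_8$. The sections $t=c$ are smooth for all but finitely many $c$. This is clear in cases (i) and (iii). In case (ii) it amounts to the smoothness of the general member of the pencil $\phi+cz^5=0$, which holds off the base points by Bertini's theorem, and at the base points because the differential there is $d\phi$. Thus $O$ is an isolated singularity, and it is terminal.

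Lemma~\ref{l:double} gives a persistent divisor over $X$ that is birational to $C\times\P^1$ and has center $P$ on $Y$. The Cartier divisor $t=0$ on $Y$ contains $P$ and is mapped to $O$. By Lemma~\ref{l:slide}, our divisor is not a Nash divisor.
\end{proof}

\begin{eg}
\label{e:higher}
Let $V\subset\P^{n-1}$ be a smooth hypersurface of degree $d=2n-3$, with equation $G(y_1,\dots,y_{n-1},t)=0$, transverse to $t=0$. It is not uniruled. The hypersurface $Y\colon x^2=G(y,t)$ has an isolated singularity. Its section $t=0$ is an isolated weighted homogeneous singularity of degree $2d$ whose weights add up to $d+2(n-1)>2d$, so it is canonical \cite{Rei}. By inversion of adjunction, $Y$ is terminal. The proof above then shows that the isolated singularity $x^2=G(y,t^3)$ has a missed divisor birational to $V\times\P^1$. By the bound of \cite{BDELU} quoted earlier, $c(n)\ge n-1$.
\end{eg}

\begin{rmk}
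If $E$ is missed over $X$ and $V$ is smooth, then $E\times V$ is missed over $X\times V$. Indeed, the arc space is a product, and the general fiber over $V$ of a resolution is a resolution of $X$. Starting from \cite{dF}, we find a missed divisor birational to $V\times\P^2$ for every $V$. So the bound in Theorem~\ref{t:higher} has no analogue when $\rd(E)\ge2$.
\end{rmk}

\section{Second family of examples}
\label{s:second}

\begin{thm}
\label{t:second}
Let $C_1,\dots,C_s$ be admissible curves of positive genus, not necessarily distinct. There is an isolated hypersurface singularity $O\in X$ of dimension $3$ such that $\pi_X^{-1}(O)$ is irreducible and $X$ has exactly $s$ non-rational missed divisors. These are persistent and birational to $C_1\times\P^1,\dots,C_s\times\P^1$.
\end{thm}

\begin{proof}
As in \cite{IK,dF}, we prescribe the singularities of the blow-up of $X$ at $O$. Let $G_i$ be the polynomial \eqref{eq:G} attached to $C_i$, and let $d_i$ be its weighted degree. Fix $N>\max d_i$ such that each $x^2-G_i$ is determined up to analytic equivalence by its $N$-jet.

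Choose distinct points $P_1,\dots,P_s\in\A^3$, and regard them as points of the hyperplane $t=0$ in $\A^3\times\A^1$. Near $P_i$ we write $x,y,z$ for the coordinates of $\A^3$ translated to $P_i$. For $m\gg N$, let $H_m,\dots,H_{m+N}$ be forms in $x_1,\dots,x_4$ of the indicated degrees that are general subject to the conditions
\begin{equation}
\label{eq:jets}
\sum_{k=0}^Nt^kH_{m+k}(u_1,u_2,u_3,1)\equiv x^2-G_i(y,z,t)\mod\fm_{P_i}^{N+1},\qquad 1\le i\le s.
\end{equation}
These conditions prescribe a finite jet of each form at each $P_i$. By Bertini's theorem, the surface $F=\{H_m=0\}\subset\P^3$ is smooth away from the $P_i$. In particular it is reduced and irreducible.

Let $X$ be a small Zariski neighborhood of the origin $O$ in the hypersurface $\sum_kH_{m+k}=0$, and let $Y=\Bl_OX$. The exceptional divisor is $F$, and $Y$ is smooth wherever this Cartier divisor is. In the chart $u_j=x_j/x_4$, $t=x_4$, the equation of $Y$ is the left side of \eqref{eq:jets}. So $Y$ has a terminal singularity at each $P_i$ by Lemma~\ref{l:cdv}, and $O$ is an isolated singularity.

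By Lemma~\ref{l:slide} the set $\pi_Y^{-1}(F)$ is irreducible. Its image $\pi_X^{-1}(O)$ is therefore irreducible, and $F$ is the only Nash divisor. Lemma~\ref{l:double} gives persistent divisors $E_i$, with center $P_i$ on $Y$ and birational to $C_i\times\P^1$. They are all missed.

It remains to show that every other missed divisor is rational. Fix $i$, drop it from the notation, and write $d=2e+1$. We take the weighted blow-up of $Y$ at $P$ with weights $(e+1,p,q,1)$, that is,
\begin{equation}
\label{eq:weights}
(g+1,g,1,1),\qquad(5,3,2,1),\qquad\text{or}\qquad(8,5,3,1).
\end{equation}
Substitute $(x,y,z,t)=(v^{e+1}\xi,v^p\eta,v^q\zeta,v\tau)$. The weighted blow-up is the quotient by $\C^*$ of a hypersurface
\[
v\xi^2=G(\eta,\zeta,\tau)+v^2(\cdots),\qquad(\xi,\eta,\zeta,\tau)\ne0.
\]
This hypersurface is smooth along $v=0$. Indeed, $dG\ne0$ if $(\eta,\zeta,\tau)\ne0$, and otherwise the derivative with respect to $v$ is $\xi^2\ne0$. The weights in \eqref{eq:weights} are pairwise coprime, so $\C^*$ acts freely off finitely many orbits. Thus the weighted blow-up has an irreducible exceptional divisor, given by $G=0$, and only isolated cyclic quotient singularities along it. These have toric resolutions, whose exceptional loci are unions of rational surfaces.

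Doing this at every $P_i$, we obtain a resolution of $X$ whose fiber over $O$ consists of $F$, of one surface for each $i$, and of rational surfaces. Every essential divisor is one of these, and the $s$ surfaces must be the $E_i$.
\end{proof}

\section{Divisors fibered in rational curves}
\label{s:mmp}

We now show that the configuration in Lemma~\ref{l:persistent} accounts for all missed divisors with $\rd=1$.

\begin{prop}
\label{p:structure}
Let $E$ be a missed divisor with $\rd(E)=1$ over a quasi-projective variety $X$, and let $Y\to X$ be a $\Q$-factorial minimal model. Then the center of $E$ on $Y$ lies in $Y_\sing$. Moreover, there are a projective birational morphism $X'\to Y$ with $X'$ normal, a normal prime divisor $T\subset X'$, and a prime divisor $Z\subset T$, such that:
\begin{enumerate}
\item $Z$ is not uniruled, and $E$ is an exceptional divisor of the minimal resolution of $\Spec\cO_{X',Z}$, birational to $Z\times\P^1$;
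\item $T$ is the unique divisor through $Z$ that is exceptional over $Y$, and $\rd(T)\ge2$;
\item there are a klt pair $(T,B)$ with $B\ge\frac12Z$ and a projective surjective morphism $T\to S$ with $\dim S<\dim T$, such that $-(K_T+B)$ is ample over $S$.
\end{enumerate}
\end{prop}

We use the theorem of Hacon and McKernan \cite{HM} that the fibers of an extremal contraction of a klt pair are rationally chain connected, and the fact that klt log Fano varieties are rationally connected \cite{Zha,HM}. The former applies to $\Q$-factorial dlt pairs after lowering the coefficients slightly, and it has the following consequence.

\begin{lem}
\label{l:uniruled}
Let $\gamma\colon A\to A'$ be the contraction of a negative extremal ray of a $\Q$-factorial dlt pair. Let $S\subset A'$ be a closed set over which all fibers have positive dimension. Then every irreducible component of $\gamma^{-1}(S)$ is uniruled.
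\end{lem}

\begin{proof}
Every point of $\gamma^{-1}(S)$ lies on a rational curve contained in a fiber. If the point belongs to only one component, then that component contains the curve.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:structure}]
Let $W\to Y$ be a projective resolution that is an isomorphism over $Y_\reg$, such that the inverse image of $Y_\sing$ is a simple normal crossing divisor $\Delta$, taken with its reduced structure. Note that $\Delta$ lies over $X_\sing$.

The center $Z_0$ of $E$ on $W$ is a component of the inverse image of $X_\sing$. Since $E$ is essential, it is the divisor obtained by blowing up the generic point of $Z_0$. If $Z_0$ had codimension at least $2$, then $\rd(E)=1$ would force $\rd(Z_0)=0$, and $E$ would be a Nash divisor by Lemma~\ref{l:wedge}. So $E$ is a divisor on $W$. It is not generically finite over its image in $X$, again by Lemma~\ref{l:wedge}. Hence it is not a divisor on $Y$, by Theorem~\ref{t:dFD}. Therefore $E$ is a component of $\Delta$. Its center on $Y$ lies in $Y_\sing$, and has codimension at least $3$ because $Y$ is terminal.

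Over $Y$, the divisor $K_W+\Delta$ is $\Q$-linearly equivalent to an effective exceptional divisor with support $\Delta$. By \cite[Theorem~1.8]{Bir1}, a minimal model program for $K_W+\Delta$ over $Y$ with ample scaling terminates, and it contracts exactly the components of $\Delta$. As $Y$ is $\Q$-factorial, the program ends with $Y$. We obtain $\Q$-factorial dlt pairs $(W_i,\Delta_i)$ and maps
\[
W=W_0\rat W_1\rat\cdots\rat W_l=Y.
\]

Suppose that a step $W_i\to W_{i+1}$ contracts a divisor $T$ onto a subvariety $S$. Then $T$ is normal. For small rational $\epsilon>0$, adjunction gives
\begin{equation}
\label{eq:adj}
\big(K_{W_i}+T+(1-\epsilon)(\Delta_i-T)\big)|_T=K_T+B,
\end{equation}
where $(T,B)$ is klt and $-(K_T+B)$ is ample over $S$. So the general fiber of $T\to S$ is rationally connected. In particular $\rd(T)\ge1$, and
\begin{equation}
\label{eq:rd1}
\text{if $\rd(T)=1$, then $S$ has codimension $2$ and is not uniruled.}
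\end{equation}

We follow the center of $E$ along the program. By \eqref{eq:rd1}, right after $E$ is contracted its center has codimension $2$ and is not uniruled. This is no longer so on $Y$. Let $i$ be the last index for which the center $Z\subset W_i$ has codimension $2$ and is not uniruled, and set $X'=W_i$.

The next step is not an isomorphism at the generic point of $Z$. It is not a flip, because $Z$ would be a component of the flipping locus, against Lemma~\ref{l:uniruled}. So it contracts a divisor $T\supset Z$ onto some $S$. The same lemma shows that $Z$ dominates $S$, since otherwise $Z$ would be a component of the inverse image of its image. Thus $S$ is the center of $E$ on $W_{i+1}$. By \eqref{eq:rd1} and the choice of $i$, we have $\rd(T)\ge2$.

If $X'$ were smooth at the generic point of $Z$, we could resolve it without changing that point. The center of $E$ would then be strictly contained in the proper transform of $T$, which lies over $X_\sing$. So $X'$ is singular along $Z$. Likewise, using a resolution that is minimal over the generic point of $Z$, we see that $E$ is one of the exceptional divisors of the minimal resolution of $\Spec\cO_{X',Z}$.

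A dlt pair is smooth at the generic points of the intersection of two boundary components of coefficient one. Hence $T$ is the only component of $\Delta_i$ through $Z$, which completes the proof of (2), and $(X',T)$ is plt at the generic point of $Z$. We now use the classification of plt surface pairs \cite[Section~3.3]{Kol}. The coefficient of $Z$ in the divisor $B$ of \eqref{eq:adj} is $1-1/m$ for some $m\ge2$, and this gives (3). Over the algebraic closure of $\C(Z)$, the exceptional curves of the minimal resolution form a chain of smooth rational curves, and $T$ meets one end transversally in a single point. The Galois group therefore preserves each curve, together with the point where it meets the preceding curve or $T$. So each curve is a projective line over $\C(Z)$, and (1) follows.
\end{proof}

To deduce Theorem~\ref{t:higher} we bound $Z$ on a Mori fiber space. A similar method is used by Birkar and Loginov \cite{BL} to bound the gonality of boundary curves on surfaces.

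\begin{proof}[Proof of Theorem~\ref{t:higher}]
We may assume that $X$ is affine. We apply Proposition~\ref{p:structure} and take $V=Z$. By \cite{BCHM}, there is a $\Q$-factorial terminal pair $(T_1,B_1)$ with $B_1\ge0$ and a crepant projective birational morphism to $(T,B)$. The divisor $-(K_{T_1}+B_1)$ is big over $S$, so $K_{T_1}$ is not pseudo-effective over $S$. By \cite{BCHM} again, a minimal model program for $K_{T_1}$ over $S$ ends with a Mori fiber space $T'\to S'$, with $T'$ terminal.

By Lemma~\ref{l:uniruled}, the program does not contract $Z$, and the proper transform $Z'\subset T'$ dominates $S'$. The divisor $-K_{T'}-\frac12Z'$ is big over $S$, hence on the generic fiber $A$ of $T'\to S'$. Setting $k=\dim A$, we get
\[
Z'|_A\cdot(-K_A)^{k-1}<2(-K_A)^k.
\]
Terminal Fano varieties of dimension less than $n$ form a bounded family \cite{Bir2}. So there are integers $m$ and $v$, depending only on $n$, such that $-mK_A$ is very ample and $(-K_A)^k\le v$. In the corresponding embedding, $Z'|_A$ has degree at most $c(n):=2m^{n-2}v$. A general linear projection over $\C(S')$ gives a dominant rational map
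\[
Z\rat S'\times\P^{k-1}
\]
of degree at most $c(n)$. The target is uniruled if $k\ge2$. It is also uniruled if $k=1$, since then $\rd(S')=\rd(T)-1\ge1$.
\end{proof}

The proposition also limits the dependence on the category found in \cite{dF}.

\begin{cor}
\label{c:analytic}
Let $E$ be an essential divisor over $X$ whose center is a point. If $\rd(E)\le1$, then $E$ is essential in the analytic category. In particular, over an isolated threefold singularity the two notions of essential divisor can differ only for rational surfaces.
\end{cor}

\begin{proof}
Nash divisors are essential in both categories \cite[Section~3]{dF}. If $E$ is missed, then $\rd(E)=1$ by Theorem~\ref{t:LJR}, and we apply Proposition~\ref{p:structure}. Every divisor of $X'$ through $Z$ other than $T$ is a divisor on $Y$. If it is mapped to a point of $X$, it is persistent by Lemma~\ref{l:minimal}. So $E$ is persistent by Lemma~\ref{l:persistent}.
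\end{proof}

\section{Terminal threefold singularities}
\label{s:three}

The remaining ingredient of Theorem~\ref{t:main} is the following.

\begin{prop}
\label{p:terminal}
Let $P\in Y$ be a three-dimensional terminal singularity, and let $E$ be a persistent divisor over it that is birational to $C\times\P^1$. Then $C$ is admissible.
\end{prop}

We first isolate the computation that produces the curves of genus $3$ and $4$. Here $\ord$ denotes the order of vanishing at the origin.

\begin{lem}
\label{l:cubic}
Let $a,b\in\C[z,t]$ satisfy
\begin{equation}
\label{eq:orders}
\ord a\ge3,\qquad\text{and either}\quad\ord a=3\quad\text{or}\quad\ord b\le5.
\end{equation}
Let $w$ be a divisorial valuation of $\C(z,t)$ centered at the origin, with residue field $k$. Suppose that, for some nonzero $\rho\in\C(z,t)$, the functions $a/\rho^2$ and $b/\rho^3$ lie in the valuation ring and their residues $\alpha,\beta$ satisfy $4\alpha^3+27\beta^2\ne0$. If $\eta$ is a root of $\eta^3+\alpha\eta+\beta$, then $k(\eta)$ is the function field of an admissible curve.
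\end{lem}

\begin{proof}
The smaller of $3\ord a$ and $2\ord b$ is at most $10$. The two numbers are different, since a common value would be a multiple of $6$ and at least $9$. So $\delta:=4a^3+27b^2$ has order at most $10$.

The valuation $w$ is the order of vanishing at a point $Q$ equal or infinitely near to the origin. Choose local coordinates $u,v$ at $Q$ such that the exceptional locus over $\A^2$ is locally empty, or $\{u=0\}$, or $\{uv=0\}$. In the last case we call $Q$ a satellite point. We have $k=\C(\zeta)$ with $\zeta=v/u$. Multiplying $\rho$ by a unit only rescales $\eta$, so we may assume that $\rho$ is a power of $u$.

Let $\sigma\in\C[z,t]$ be nonzero, and let $m$ be the multiplicity at $Q$ of the proper transform of $\sigma=0$. The residue of $\sigma/u^{w(\sigma)}$ is $\zeta^j$ times a polynomial of degree at most $m$, where $j\ge0$, and $j=0$ unless $Q$ is a satellite point. We always have $m\le\ord\sigma$. A satellite point is proximate to an earlier point other than its immediate predecessor, so in that case the proximity inequality gives $2m\le\ord\sigma$.

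In particular $\alpha$ and $\beta$ are polynomials in $\zeta$, and $\bar\delta:=4\alpha^3+27\beta^2$ is the residue of $\delta/u^{w(\delta)}$. If $[k(\eta):k]\le2$, there is nothing to prove. Otherwise we have a triple cover of $\P^1$, of genus $g$, whose ramification divisor has degree $2g+4$. Each point of $\P^1$ contributes at most $2$ to this degree. A finite point also contributes at most the order of vanishing of $\bar\delta$ there.

If $Q$ is a satellite point, then $\bar\delta$ has at most $5$ nonzero roots, counted with multiplicity. So $2g+4\le5+2+2$, and $g\le2$.

Otherwise $\deg\bar\delta\le10$. By \eqref{eq:orders}, one of the inequalities $\deg\alpha\le3$ and $\deg\beta\le5$ holds, and the bound on $\deg\bar\delta$ then gives the other. We have $2g+4\le\deg\bar\delta+2$, so $g\le4$. If $g=4$, then $\deg\bar\delta=10$, and hence $\deg\beta=5$. In this case there is a single point over $\zeta=\infty$. The functions $\zeta$ and $\eta$ have poles of order $3$ and $5$ at this point, and no other poles. Since $\langle3,5\rangle$ has four gaps, it is the Weierstrass semigroup of the point.
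\end{proof}

We use the classification of terminal singularities in the following form.

\begin{lem}
\label{l:forms}
A three-dimensional terminal singularity is analytically isomorphic to the germ at the origin of $\{\psi=0\}/\mu_r$. Here $\mu_r$ acts diagonally on the coordinates $x,y,z,t$ and faithfully on $z,t$, the hypersurface has at most an isolated singularity at the origin, and $\psi$ is a semi-invariant polynomial of one of the forms
\begin{itemize}
\item[(a)] $xy+b(z,t)$;
\item[(b)] $x^2+y^2+b(z,t)$, or $x^2+ty^2+a(z,t)y+b(z,t)$ with $\ord a\ge2$;
\item[(c)] $x^2+y^3+a(z,t)y+b(z,t)$, with $a$ and $b$ as in \eqref{eq:orders}.
\end{itemize}
\end{lem}

\begin{proof}
We go through the list of Mori and Reid \cite{Mor}, \cite[Section~6]{Rei}. An isolated singularity is finitely determined, and this holds equivariantly, as one sees by averaging the vector field in the usual homotopy argument. So we may discard terms of high order.

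Types $cA$ and $cA/r$, which include the quotient singularities, have form (a), with $z$ of weight prime to $r$. Types $cAx/2$ and $cAx/4$ have the first form in (b), with weights $\frac12(0,1,1,1)$ and $\frac14(1,3,1,2)$. Types $cE$ and $cE/2$ have form (c), the latter with weights $\frac12(1,0,1,1)$. Type $cD/3$ has weights $\frac13(0,1,2,2)$ and equation $x^2+\theta(y,z,t)$, where $\theta$ has order $3$ and its cubic part is $y^3$ plus a nonzero form in $z,t$. By Weierstrass preparation, after rescaling $x$ and completing the cube, it takes form (c) with $\ord b=3$.

For types $cD$ and $cD/2$ the equation is again $x^2+\theta(y,z,t)$ with $\ord\theta=3$. In type $cD$ the cubic part $\theta_3$ is not a cube, so the plane cubic $\theta_3=0$ has a smooth point. In type $cD/2$ the weights are $\frac12(1,1,1,0)$, and $\theta_3$ is the sum of a multiple of $t^3$ and of $t$ times a nonzero quadratic form in $y,z$. In both cases, after an equivariant linear change, $\theta_3$ is $ty^2$ plus terms of degree at most $1$ in $y$. Then $\partial_t\theta_3$ is monic of degree $2$ in $y$. For $j\ge4$, divide the part of degree $j$ of $\theta$ by $\partial_t\theta_3$, and let $\sigma$ be the quotient. The equivariant substitution $t\mapsto t-\sigma$ replaces that part by the remainder, and does not change the parts of lower degree. Doing this for $j=4,5,\dots$ up to the order of determinacy gives the second form in (b).
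\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:terminal}]
Since persistence is an analytic property, we may take $Y$ to be the affine variety $\{\psi=0\}/\mu_r$ of Lemma~\ref{l:forms}. Let $K=\C(Y)$ and $L=\C(z,t)^{\mu_r}$. As the action on $z,t$ is faithful, there are monomials $m_1,m_2$ in $z,t$ such that $x'=m_1x$ and $y'=m_2y$ are invariant, and $K=L(x',y')$. In cases (a) and (b), $K$ is the function field of a conic over $L$, which is smooth because the singularity is isolated. In case (c), it is the function field of the elliptic curve
\begin{equation}
\label{eq:elliptic}
(m_2^3/m_1^2)\,x'^2+y'^3+(m_2^2a)\,y'+m_2^3b=0.
\end{equation}

The restriction of $\val_E$ to $L$ is nontrivial, hence divisorial, and it is centered at the origin of $\A^2/\mu_r$. Let $R$ be its valuation ring, $\varpi$ a uniformizer, and $k$ the residue field. Exceptional curves over $\A^2$ are rational, so $k\cong\C(\P^1)$ by L\"uroth's theorem.

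Let $\cM$ be the following regular proper model of $K$ over $R$. For the elliptic curve we take the minimal regular model. For the conic we diagonalize the equation and take
\[
X_0^2+\epsilon_1X_1^2+\epsilon_2\varpi^jX_2^2=0,\qquad\epsilon_1,\epsilon_2\in R^*,\quad j\in\{0,1\}.
\]
The model $\cM$ need not map to $Y$ near the center of $E$, and we first correct this.

Put $h=x^r+y^r$ in case (a), and $h=y^r$ in the other cases. The coordinate ring $\C[Y]$ is integral over $\C[z^r,t^r,h]$. Let $\cN$ be the normalization in $K$ of the line $\P^1_R$ with coordinate $h$, and let $D$ be a component of its special fiber. We claim that
\begin{equation}
\label{eq:two}
\text{the algebraic closure of $k$ in the function field of $D$ has degree at most $2$.}
\end{equation}
The ring $\C[Y]$ is contained in the valuation ring of $D$, and the residue of $h$ is transcendental over $k$. After exchanging $x$ and $y$ in case (a), if necessary, the residue of $y^r$ is then transcendental over $k$. Now $y^r$ is $y'^r$ times an element of $L$. It follows that $\val_D$ restricts to a valuation of $L(y')$ that is monomial in $y'$, and the residue field of such a valuation is purely transcendental over $k$. Since $[K:L(y')]\le2$, this proves \eqref{eq:two}.

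Blow up the centers of the finitely many $D$ on $\cM$, and repeat until each of them is a component of the special fiber. Call the result $\cM'$. Each new curve is a projective line over the residue field of a closed point that is the center of some $D$. By \eqref{eq:two}, this field has degree at most $2$ over $k$. The map $\cN\rat\cM'$ contracts no curve, so $\cM'\to\cN$ is a morphism by Zariski's main theorem.

Consider the local ring of $\cM'$ at the center of $E$. It contains $z^r$ and $t^r$, and it contains $h$ because $h\colon\cM'\to\P^1_R$ is a morphism and $\val_E(h)>0$. Being normal, it contains $\C[Y]$. It is regular and essentially of finite type over $\C$, so it is a local ring of some resolution of $Y$. As $E$ is persistent, we conclude that \emph{$E$ is a component of the special fiber of $\cM'$}.

Let $k_E$ be the algebraic closure of $k$ in the function field of $E$. If the geometric components of $E$ over $k$ are rational curves, then $E$ is birationally ruled over the curve with function field $k_E$, so $k_E\cong\C(C)$. In this situation $C$ is admissible as soon as $[k_E:k]\le2$. This covers the curves contracted by $\cM'\to\cM$, and all components of the special fiber of $\cM$ in the conic case.

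We are left with the components of the special fiber of the minimal model of \eqref{eq:elliptic}, for which we refer to \cite{Tat}. If the fiber is smooth, then $E$ is covered by elliptic curves. These are not fibers of $E\rat C$, so they dominate $C$, and $C$ has genus at most $1$. For the other Kodaira types all geometric components are rational, and $[k_E:k]$ is the length of a Galois orbit of components. The Galois group acts on the dual graph and fixes the component meeting the zero section. So all orbits have length at most $2$, except possibly in type $I_0^*$, where the other three components of multiplicity one may be conjugate.

Suppose that $E$ corresponds to such an orbit. A minimal Weierstrass equation has the form $X_1^2=X_2^3+\varpi^2a_0X_2+\varpi^3b_0$, where $a_0,b_0\in R$ and $4a_0^3+27b_0^2$ is a unit. By Tate's algorithm, $k_E$ is generated over $k$ by a root of the reduction of $\eta^3+a_0\eta+b_0$. Comparing with \eqref{eq:elliptic}, we have
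\[
a_0=a/\rho^2,\qquad b_0=b/\rho^3
\]
for some $\rho\in\C(z,t)$. We extend the valuation from $L$ to $\C(z,t)$ and apply Lemma~\ref{l:cubic}. It shows that there is a finite morphism $\widetilde C\to C$ from an admissible curve $\widetilde C$.

If this morphism has degree $1$, we are done. If $\widetilde C$ has gonality at most $2$, then so does $C$. In the remaining case the degree is at least $2$ and $\widetilde C$ has genus at most $4$, so $C$ has genus at most $2$ by the Riemann--Hurwitz formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Rational surfaces occur by \cite{dF}, and the other surfaces in the statement occur by Theorem~\ref{t:first}.

Conversely, let $E$ be a missed divisor over a threefold $X$, which we may assume to be affine. By Theorem~\ref{t:LJR}, either $E$ is rational or $\rd(E)=1$. In the second case we apply Proposition~\ref{p:structure}. The center of $E$ on the minimal model $Y$ is a terminal singular point $P$, and $E$ is birational to $C\times\P^1$, where $C$ is the normalization of $Z$. The only divisor of $X'$ through $Z$ that can be mapped to $P$ is $T$, and $\rd(T)=2$. By Lemma~\ref{l:persistent}, applied to $X'\to Y$, the divisor $E$ is persistent over $P\in Y$. So $C$ is admissible by Proposition~\ref{p:terminal}.
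\end{proof}

\section{Divisors of small discrepancy}

Non-rational divisors over terminal threefold points have been studied before, independently of the Nash problem. Prokhorov \cite{Pro} showed that over a point of type $cA/r$ all divisors of discrepancy at most $1$ are rational. Stepanov \cite{Ste1,Ste2} described the non-rational divisors of discrepancy at most $1$ over the other terminal points, under non-degeneracy assumptions on the equation. Ruled surfaces over hyperelliptic curves and over curves of small genus appear in his work as exceptional divisors of weighted blow-ups. The divisors extracted by \eqref{eq:weights} have discrepancy $1$ over the auxiliary variety $Y$, and they are of this kind.

What Sections~\ref{s:first} and~\ref{s:second} add is that these divisors remain essential, and lose their family of arcs, when a Cartier divisor through the singular point is contracted. In the other direction, Proposition~\ref{p:terminal} makes no assumption on the discrepancy or on the equation. It assumes persistence instead, which is the property that Proposition~\ref{p:structure} and Lemma~\ref{l:persistent} provide for a missed divisor over an arbitrary threefold.

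\end{document}
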